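# Chordal Vertex Deletion: single-exponential time, constant-factor approximation, and a tight Erdős–Pósa bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Chordal Vertex Deletion can be solved in time $2^{O(k)}n^{O(1)}$ and that its weighted version has a polynomial-time constant-factor approximation. We also show that every graph has either $k$ disjoint holes or a set of $O(k\log k)$ vertices meeting all holes. The best previous bounds were $2^{O(k\log k)}n^{O(1)}$, $O(\log^2 n)$ and $O(k^2\log k)$, respectively. All three results rest on one inequality for a vertex weighting that plays the role of the degree in Feedback Vertex Set.

## 1. Introduction

A *hole* is an induced cycle of length at least four, and a graph is *chordal* if it has no hole. A *cover* of $G$ is a vertex set $X$ such that $G-X$ is chordal. Let $\tau(G)$ be the minimum size of a cover. Chordal Vertex Deletion asks whether $\tau(G)\le k$.

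Cao and Marx [9] drew attention to the similarity between this problem and Feedback Vertex Set. The latter has single-exponential algorithms, a constant-factor approximation, and the $O(k\log k)$ packing–covering bound of Erdős and Pósa [11]. The three corresponding statements for holes have been open.

**Exact algorithms.** Marx [18] proved fixed-parameter tractability. The best known dependence on $k$ is $2^{O(k\log k)}$, due to Cao and Marx [9], who called a $c^kn^{O(1)}$ algorithm "elusive". Włodarczyk [20] obtained single-exponential dependence on treewidth. Guillemot [15] recently restated the question. He solved the compression problem in time $(L+1)^{3k}n^{O(1)}$, where $L$ bounds the length of induced paths outside the given cover.

**Theorem 1.** *Given an $n$-vertex graph with nonnegative vertex costs and an integer $k$, one can find a cheapest cover among those of size at most $k$, or report that none exists, in deterministic time $2^{O(k)}n^{O(1)}$ and polynomial space.*

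Time $2^{o(k)}n^{O(1)}$ is impossible under the Exponential Time Hypothesis. Indeed, Vertex Cover reduces to the problem by adding a path of length three parallel to every edge.

**Approximation.** After work of Jansen and Pilipczuk [16], the best known ratios are $O(\log^2 n)$, by Agrawal, Lokshtanov, Misra, Saurabh and Zehavi [3], and $O(\tau\log\tau)$ in the unweighted case, by Kim and Kwon [17]. Whether a constant ratio is possible was asked in [3]. Ahn, Kim and Lee [4] obtained one for deletion to the subclass of ptolemaic graphs, and noted that even $O(\log n)$ was unknown for chordal graphs.

**Theorem 2.** *Weighted Chordal Vertex Deletion has a deterministic polynomial-time $335$-approximation algorithm.*

**Packing and covering.** Kim and Kwon [17] proved that a graph without $k$ disjoint holes has a cover of size $O(k^2\log k)$. Subdividing the examples of Erdős and Pósa gives the lower bound $\Omega(k\log k)$. We close this gap.

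**Theorem 3.** *Given a graph $G$ and an integer $k\ge2$, one can find in polynomial time either $k$ vertex-disjoint holes or a cover of size $O(k\log k)$. Moreover, for any nonnegative costs, the linear program for hitting all holes of a non-chordal graph $G$ has integrality gap $O(\log(\tau(G)+1))$.*

We have not optimized the constants, and the one in Theorem 1 is large. The results concern vertex deletion. We do not treat the edge operations that [9] also allows.

### Method

Holes of length at most six are easy to handle, so suppose there are none. For each clique $S$, we count the independent cycles, modulo triangles, in the common neighbourhood of $S$. Let $B$ be the sum of these counts. We construct a vertex weighting $w$ with three properties.

1. Every cover $X$ has $w(X)\ge B$ (Section 3).
2. Every inclusion-minimal cover is a union of at most $B$ cliques (Section 4).
3. If $U$ is a union of $t$ cliques and $X$ is any cover, then $w(U)=O(t+w(X))$ (Section 5).

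The third property is the main point. Sections 6–8 derive the three theorems.

Several ingredients have precedents. Cao and Marx [9] use that a vertex adjacent to four vertices of a long shortest hole is adjacent to all of it, and our "tight paths" share this property. Cycle spaces modulo triangles, and representations over graphs of maximal cliques, appear in work on locally chordal graphs [1, 2]. Lemma 4.2 adapts the maximum-spanning-tree description of clique trees [7]. Local ratio [5, 6] and branching on vertices of high degree [8] are standard tools for Feedback Vertex Set.

## 2. Preliminaries

Cliques may be empty, "minimal" refers to inclusion, and logarithms are binary. Two vertices *touch* if they are equal or adjacent. A vertex or set touches a set if some corresponding pair of vertices touch. We write $d_H$ for distance in $H$ and $S+v$ for $S\cup\{v\}$. A graph is *reduced* if it is not chordal and has no hole of length 4, 5 or 6.

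We use the following known facts.

* A graph is chordal if and only if it is an intersection graph of subtrees of a tree. A chordal graph has a *clique tree*: a tree on its maximal cliques in which those containing any given vertex form a subtree [14].
* A chordal graph has a *perfect elimination ordering*: the later neighbours of each vertex form a clique [13].
* A graph with no hole of length four has $O(n^2)$ maximal cliques [12], which can be listed in polynomial time [19].
* A graph of minimum degree at least 3 and girth greater than $6\log r+3$ has a minor of minimum degree greater than $r$ [10].

Let $Z(H)$ be the cycle space of $H$ over $\mathbb F_2$ and let $\beta(H)=\dim Z(H)$. Let $\Delta(H)$ be the subspace spanned by the triangles. Splitting cycles along chords shows that $Z(H)=\Delta(H)$ when $H$ is chordal.

Suppose $H$ has minimum degree at least two. Its *branch vertices* are its vertices of degree at least three, together with one chosen vertex in each component that is a cycle. They divide the edges into *threads*: paths or cycles that start and end at branch vertices and contain no other branch vertex. Counting degrees shows that there are at most $2\beta(H)$ branch vertices and at most $3\beta(H)$ threads. Every cycle is a union of threads, and deleting the edges of one thread lowers $\beta$ by at most one.

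**Throughout Sections 3–5, $G$ is reduced.**

## 3. The weighting

The *link* $L_S$ of a clique $S$ is the subgraph induced by the vertices outside $S$ that are adjacent to all of $S$. In particular $L_\emptyset=G$. Put
$$b_S=\dim Z(L_S)/\Delta(L_S),\qquad B=\sum_S b_S .$$

**Lemma 3.1.** *If $a,b\in L_S$ and $d_{G-S}(a,b)\le4$, then $d_{L_S}(a,b)=d_{G-S}(a,b)$.*

*Proof.* Take a shortest $a$–$b$ path in $G-S$. Suppose some $s\in S$ has a non-neighbour on it. A maximal run of non-neighbours of $s$, the two path vertices flanking the run, and $s$ then form a hole of length at most six. So the path lies in $L_S$. ∎

**Lemma 3.2.** *If $b_S>0$, then $S=N(a)\cap N(b)$ for some vertices $a,b$. Hence there are at most $n^2$ such cliques, and they can be found in polynomial time.*

*Proof.* Let $C$ be a shortest cycle of $L_S$ outside $\Delta(L_S)$. Distances in $C$ equal distances in $L_S$, since a shortcut would express $C$ as a sum of shorter cycles. Thus $C$ is a hole, and has length at least seven. Choose $a,b$ at distance three on $C$. By Lemma 3.1 they have no common neighbour outside $S$. ∎

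In a graph of minimum degree at least two, call a vertex *deep* if its distance from every branch vertex is at least five.

**Lemma 3.3.** *For each $S$ with $b_S>0$, one can find in polynomial time a subgraph $\Gamma_S\subseteq L_S$ of minimum degree at least two such that:*

* (a) *$\beta(\Gamma_S)=b_S$ and $Z(\Gamma_S)\cap\Delta(L_S)=0$;*
* (b) *if $a$ is deep in $\Gamma_S$, $b\in\Gamma_S$, and $d_{G-S}(a,b)\le4$, then $d_{\Gamma_S}(a,b)=d_{G-S}(a,b)$.*

*Proof.* By Lemma 3.1 we may measure distances in $L_S$ instead of $G-S$. We treat each component $L$ of $L_S$ with $Z(L)\ne\Delta(L)$ separately and take the union of the results.

Starting from $\Gamma=L$, we maintain a connected subgraph $\Gamma$ with $Z(\Gamma)+\Delta(L)=Z(L)$. If $Z(\Gamma)\cap\Delta(L)$ has a nonzero element, delete one of its edges. If $\Gamma$ has a vertex of degree one, delete it. Both steps preserve the invariant. When neither applies, the degree condition and (a) hold for this component.

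Suppose then that (b) fails for $a,b$, and choose such a pair with $d=d_L(a,b)\le 4$ minimum. On a shortest $a$–$b$ path in $L$, let $a'$ be the last vertex of $\Gamma$ before $b$. Let $P$ be the subpath from $a'$ to $b$, and let $q$ be its length. By minimality, $d_\Gamma(a,a')=d-q$. Hence $a'$ has $\Gamma$-distance greater than $q$ from $b$ and from every branch vertex. In particular, $P$ shares only its ends with $\Gamma$.

Take a cycle of $\Gamma\cup P$ through $P$. Adding a suitable element of $Z(\Gamma)$ gives an element $z\in Z(\Gamma\cup P)\cap\Delta(L)$ that contains $P$. By parity, $z$ contains an edge of $\Gamma$ at $a'$. Let $P'$ be the path of length $q+1$ that starts at $a'$ with this edge and follows its thread. The internal vertices of $P'$ have degree two in $\Gamma\cup P$, so $z$ contains $P'$.

Add $P$ to $\Gamma$, and delete the edges and internal vertices of $P'$. The result is connected, because $P'$ lay on a cycle. The cycle-space condition survives, because we may add $z$ to any cycle that used $P'$.

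Every step decreases the number of edges, so the process ends in polynomial time. ∎

Fix these graphs $\Gamma_S$. Together they have at most $3B$ threads, where threads for different $S$ are counted separately. An *incidence* is a pair $(\theta,v)$ in which $\theta$ is one of these threads and $v$ is a vertex of $\theta$. Define
$$w(v)=\text{the number of incidences }(\theta,v).$$

**Lemma 3.4.** *Every cover $X$ meets every cycle of every $\Gamma_S$, and $w(X)\ge B$.*

*Proof.* A cycle of $\Gamma_S-X$ would lie in the chordal graph $L_S-X$ and hence in $\Delta(L_S)$, contrary to Lemma 3.3(a). So deleting the edges of all threads that meet $X$ leaves a forest. Therefore $X$ meets at least $b_S$ threads of $\Gamma_S$. Sum over $S$. ∎

All but at most ten vertices of a thread of $\Gamma_S$ are deep. The deep vertices, if there are any, form a path. We call it a *tight path* with *apex set* $S$.

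By Lemma 3.3(b), two deep vertices of $\Gamma_S$ at distance $d\le4$ in $G-S$ lie on the same tight path, at distance $d$ along it. In particular, tight paths are induced in $G$.

**Lemma 3.5.** *Let $Q,Q'$ be subpaths of tight paths with apex sets $S,S'$.*

* (a) *A vertex outside $S$ touches at most three vertices of $Q$.*
* (b) *If $S=S'$ and $Q$ touches $Q'$, then they lie on the same tight path.*
* (c) *If $S\ne S'$ and at least 16 vertices of one of the two paths touch the other, then $Q\cap S'\neq\emptyset$ or $Q'\cap S\neq\emptyset$.*

*Proof.* Parts (a) and (b) follow from the preceding observation. For (c), suppose both intersections are empty. By symmetry we may assume there is some $s\in S\setminus S'$. Any two vertices of $Q'$ that touch $Q$ are joined through $Q$ and $s$ by a walk of length at most four in $G-S'$. So at most five vertices of $Q'$ touch $Q$. By (a), at most fifteen vertices of $Q$ touch $Q'$. This contradicts the hypothesis. ∎

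## 4. Covers and spanning trees

We consider graphs $R$ whose nodes are the maximal cliques of $G$. The *label* of an edge $e=KK'$ is the clique $\ell(e)=K\cap K'$. For a clique $S$, let $R_S$ be the subgraph induced by the nodes containing $S$, and write $R_v=R_{\{v\}}$.

Fix an edge-minimal $R$ such that $R_S$ is connected for every clique $S$, including $S=\emptyset$. The condition says exactly that any two nodes $K,K'$ are connected in $R_{K\cap K'}$. So $R$ can be found in polynomial time by deleting edges from the complete graph.

Every edge $e$ is a bridge of $R_{\ell(e)}$. Otherwise $e$ could be deleted, since every $R_S$ containing $e$ contains $R_{\ell(e)}$.

**Lemma 4.1.** $\beta(R)\le B$.

*Proof.* Put $W_S=\sum_{v\in L_S}Z(R_{S+v})$, a subspace of $Z(R_S)$. We show that
$$\dim Z(R_S)/W_S\le b_S. \tag{1}$$
This suffices. Choose, for each $S$, at most $b_S$ vectors spanning $Z(R_S)$ modulo $W_S$. By downward induction on $|S|$, the span of all chosen vectors contains every $Z(R_S)$, including $Z(R)$.

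We work in the edge space of $R_S$ modulo $W_S$. For each $v\in L_S$, fix a node $K_v$ of $R_{S+v}$. For a node $K$ of $R_{S+v}$, let $\pi_v(K)$ be the class of a $K_v$–$K$ path in $R_{S+v}$. This class does not depend on the path. For an edge $uv$ of $L_S$, define
$$\varphi(uv)=\pi_u(K)+\pi_v(K),\qquad\text{where }K\supseteq S+u+v .$$
The choice of $K$ does not matter. Indeed, a $K$–$K'$ path in the connected graph $R_{S+u+v}$ represents both $\pi_u(K)+\pi_u(K')$ and $\pi_v(K)+\pi_v(K')$.

Extend $\varphi$ linearly. It vanishes on triangles, because one $K$ can be used for all three edges. Hence $\dim\varphi(Z(L_S))\le b_S$.

Now let $K_1\cdots K_r$ be a cycle of $R_S$, with indices modulo $r$. Its edges are not bridges of $R_S$, so we can choose $v_i\in (K_i\cap K_{i+1})\setminus S$. The class of the cycle is
$$\sum_i\bigl(\pi_{v_i}(K_i)+\pi_{v_i}(K_{i+1})\bigr)=\sum_i\bigl(\pi_{v_{i-1}}(K_i)+\pi_{v_i}(K_i)\bigr).$$
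Terms with $v_{i-1}=v_i$ vanish, and the other terms equal $\varphi(v_{i-1}v_i)$. So this class is the image of a closed walk in $L_S$, and lies in $\varphi(Z(L_S))$. This proves (1). ∎

For a spanning tree $T$ of $R$, let
$$X(T)=\{v: T\cap R_v\text{ is disconnected}\}.$$

**Lemma 4.2.** *A set $X$ is a cover if and only if $X\supseteq X(T)$ for some spanning tree $T$ of $R$.*

*Proof.* The graph $G-X(T)$ is the intersection graph of the subtrees $T\cap R_v$, so it is chordal.

Conversely, let $X$ be a cover, which we may assume is not $V(G)$. Give each pair $KK'$ of nodes the value $|(K\cap K')\setminus X|$. Any tree on $V(R)$ has total value at most $\sum_{v\notin X}(|V(R_v)|-1)$. Equality holds exactly when, for every $v\notin X$, the nodes containing $v$ form a subtree.

Some tree attains equality. Take a clique tree of $G-X$ and extend each of its nodes to a maximal clique of $G$. Then attach each remaining maximal clique $K$ as a leaf to one of these nodes containing $K\setminus X$.

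Among the trees attaining equality, choose $T$ with the most edges in $R$. Suppose it has an edge $KK'\notin E(R)$. A $K$–$K'$ path in $R_{K\cap K'}$ has an edge joining the two components of $T-KK'$. Exchanging $KK'$ for that edge does not decrease the value, which contradicts the choice of $T$. So $T\subseteq R$ and $X(T)\subseteq X$. ∎

Every vertex of $X(T)$ lies in the label of one of the $\beta(R)$ edges outside $T$. Together with Lemma 4.1, this gives the following.

**Corollary 4.3.** *Every minimal cover is a union of at most $B$ cliques. In particular, $B\ge1$.*

The graph $R$ consists of its 2-core (its largest subgraph of minimum degree at least two) with trees attached. By the *threads* and *branch nodes* of $R$ we mean those of its 2-core. A spanning tree of $R$ omits at most one edge from each thread, and omits no other edge.

## 5. The main inequality

**Theorem 5.1.** *If $X$ is a cover and $U$ is a union of $t$ cliques, then*
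$$w(U)\le104\,t+231\,w(X).$$

We cut the tight paths into blocks, each containing a fixed number of vertices of $U$. We then arrange the blocks in a forest in which all but $2t$ of them have at least two children.

*Proof.* **Step 1: an order on $G-X$.** Fix a perfect elimination ordering of $G-X$. Form a rooted forest by making the parent of each vertex its earliest later neighbour, if it has one. Write $u<v$, and say that $v$ is *above* $u$, if $v$ is a proper ancestor of $u$. The vertices above any given vertex form a chain.

Every later neighbour of $u$ other than its parent is a later neighbour of that parent. By induction:

* (E1) Adjacent vertices are comparable.
* (E2) If $u<v<z$ and $uz$ is an edge, then $vz$ is an edge.

It follows that no internal vertex of an induced path is below both its neighbours on the path. So every induced path of $G-X$ splits into at most two vertex-disjoint increasing paths.

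For each of the $t$ cliques not contained in $X$, *mark* its lowest vertex outside $X$. Let $D$ consist of the marks and the lowest common ancestors of pairs of marks, where these exist. Then $|D|\le2t$. We need one property of $D$.

* (E3) If $y<y'$ are non-adjacent vertices of $U\setminus X$, then some $p\in D$ satisfies $y<p\le y'$.

To prove it, let $m\le y$ and $m'\le y'$ be the marks of cliques containing $y$ and $y'$. Their lowest common ancestor $p$ satisfies $p\le y'$, and it is comparable with $y$. If $p\le y$, then $m'\le y<y'$. Since $m'y'$ is an edge, $yy'$ would be an edge by (E2). Hence $y<p$.

**Step 2: blocks.** Delete $X$ from each tight path and split the remaining pieces into increasing paths. By Lemma 3.4, this gives at most $2(3B+w(X))\le8w(X)$ increasing paths.

On each increasing path, divide the vertices of $U$, starting from the bottom, into consecutive groups of 26. At most 25 are left over. A group $y_1<\dots<y_{26}$ defines a *block*, namely the subpath from $y_1$ to $y_{25}$. Let $N$ be the number of blocks.

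Consider an incidence $(\theta,v)$ with $v\in U$. Either $v$ is not deep on $\theta$, or $v\in X$, or $v$ is left over, or $v$ is in a group. Therefore
$$w(U)\le30B+w(X)+200\,w(X)+26N\le231\,w(X)+26N .$$
It remains to show that $N\le4t$.

Blocks on the same tight path are separated by at least one vertex. By Lemma 3.5(b), distinct blocks with the same apex set therefore do not touch.

For a block $Q$ with apex set $S$, we use the following terms.

* $A(Q)=S\setminus X$.
* The *head* of $Q$ is the set of its 16 highest vertices.
* $h_i(Q)$ is the $i$-th highest vertex of $Q$.
* $Q$ *passes* a vertex $p$ if $\min Q\le p$ and $p$ is below every vertex of the head.
* The two *anchors* of $Q$ are vertices $p_1,p_2\in D$ with $y_1<p_1\le y_3$ and $y_5<p_2\le y_7$, chosen using (E3).

At least 18 vertices of $Q$ lie above each anchor. In particular, $Q$ passes its anchors.

**Claim 1.** *Each $u\in A(Q)$ is above $h_3(Q)$, and is adjacent to every $p$ with $\min Q\le p\le h_3(Q)$.*

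The vertex $u$ is adjacent to all of $Q$, so it is comparable with $h_3(Q)$. If $u<h_3(Q)$, then (E2) makes $h_3(Q)$ and $h_1(Q)$ adjacent, which is impossible. The second assertion follows from (E2) applied to the edge between $\min Q$ and $u$.

**Claim 2.** *If distinct blocks $Q,Q'$ pass a common vertex, then $Q'\cap A(Q)\ne\emptyset$ or $Q\cap A(Q')\ne\emptyset$.*

Both heads lie on the chain above the common vertex. By symmetry, assume $h_1(Q)\le h_1(Q')$. Each vertex in the head of $Q$ then belongs to $Q'$ or lies between two consecutive vertices of $Q'$. By (E2), it touches $Q'$. So the apex sets differ, and Lemma 3.5(c) applies. The claim follows because blocks avoid $X$.

**Step 3: nesting of blocks.** Write $Q\prec Q'$ if

1. $Q'\cap A(Q)$ is nonempty and disjoint from the head of $Q'$, and
2. $\min Q'\le h_6(Q)$.

**Claim 3.** *If $Q\prec Q'$, then $Q'$ passes $h_6(Q)$ and $A(Q')\subsetneq A(Q)$. In particular, $\prec$ is acyclic.*

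Take $u\in Q'\cap A(Q)$. By Claim 1,
$$\min Q'\le h_6(Q)<h_3(Q)<u,$$
and $u$ is below the head of $Q'$. So $Q'$ passes $h_6(Q)$. By Claim 1 applied to $Q'$, each $s\in A(Q')$ is adjacent to the four vertices $h_6(Q),\dots,h_3(Q)$. Lemma 3.5(a) gives $s\in A(Q)$. Finally, $u\in A(Q)\setminus A(Q')$.

**Claim 4.** *If $Q\prec Q'$ and $Q\prec Q''$ with $Q'\ne Q''$, then $Q'\prec Q''$ or $Q''\prec Q'$.*

Both $Q'$ and $Q''$ pass $h_6(Q)$. By Claim 2 we may assume that $Q''\cap A(Q')\neq\emptyset$. By Claim 3 this set is contained in $Q''\cap A(Q)$, so it avoids the head of $Q''$. Also $\min Q''\le h_6(Q)<h_6(Q')$. Hence $Q'\prec Q''$.

**Claim 5.** *Suppose distinct blocks $Q,Q'$ share an anchor $p$. Then each vertex of $Q'\cap A(Q)$ is one of the two lowest vertices of $Q'$ above $p$. Moreover, $Q\prec Q'$ or $Q'\prec Q$.*

Let $z$ be the lowest vertex of $Q'$ above $p$, and let $u\in Q'\cap A(Q)$. By Claim 1, $u$ is above $p$ and adjacent to $p$. By (E2), $u$ touches $z$. The first assertion follows because $Q'$ is induced.

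For the second assertion, Claim 2 lets us assume that $Q'\cap A(Q)\ne\emptyset$. This set avoids the head of $Q'$, since at least 18 vertices of $Q'$ are above $p$. Also $\min Q'<p<h_6(Q)$. Hence $Q\prec Q'$.

**Step 4: counting.** By Claims 3 and 4, the blocks $Q'$ with $Q\prec Q'$ are linearly ordered by $\prec$. If there are any, call the first one the *parent* of $Q$. This defines a rooted forest on the blocks.

If $Q\prec Q'$, then the parent of $Q$ either equals $Q'$ or is itself $\prec Q'$. Iterating and using Claim 3, we obtain:
$$\text{if }Q\prec Q',\text{ then }Q'\text{ has a child }Q^*\text{ with }A(Q^*)\subseteq A(Q). \tag{2}$$

By Claims 3 and 5, the blocks having a given anchor are linearly ordered by $\prec$. Call a block *initial* if it comes first at one of its anchors. There are at most $|D|\le2t$ initial blocks.

Let $Q'$ be a block that is not initial, with group $y_1,\dots,y_{26}$ and anchors $p_1,p_2$. For $i=1,2$ there is a block $Q_i\prec Q'$ having $p_i$ as an anchor. Let $Q_i^*$ be the child of $Q'$ given by (2).

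Suppose $Q_1^*=Q_2^*$. Any $u\in Q'\cap A(Q_1^*)$ then lies in both $A(Q_1)$ and $A(Q_2)$. Claim 5 at $p_1$ gives $u\le y_5$, while Claim 5 at $p_2$ gives $u>p_2>y_5$. This is a contradiction.

So every non-initial block has at least two children. In a rooted forest, there are no more such nodes than leaves, and here every leaf is initial. Thus $N\le4t$. ∎

Combining Theorem 5.1 with Lemma 3.4 and Corollary 4.3 gives the form we use most.

**Corollary 5.2.** *Let $X$ be a cover. If $U$ is a union of at most $B$ cliques, then $w(U)\le335\,w(X)$. In particular, this holds for every minimal cover $U$.*

## 6. Proof of Theorem 2

For every non-chordal graph, we can compute in polynomial time a nonzero integer weighting $w\ge0$ such that
$$w(Y)\le335\,w(X)\quad\text{for every minimal cover }Y\text{ and every cover }X. \tag{3}$$
If there is a hole of length at most six, take its indicator function. Otherwise use Corollary 5.2.

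The following procedure returns a minimal cover of $G$, given costs $c\ge0$.

1. If $G$ is chordal, return $\emptyset$.
2. If some vertex $v$ has $c(v)=0$, recursively compute a cover $Y$ of $G-v$. Return $Y$ if it is a cover of $G$, and $Y+v$ otherwise.
3. Otherwise compute $w$. Let $\lambda$ be the largest number such that $c'=c-\lambda w\ge0$, and return the result for $(G,c')$.

Step 2 preserves minimality. We claim by induction that the output $Y$ satisfies $c(Y)\le335\,c(X)$ for every cover $X$. In Step 2 this holds because $X\setminus\{v\}$ is a cover of $G-v$. In Step 3, induction and (3) give
$$c(Y)=c'(Y)+\lambda w(Y)\le335\bigl(c'(X)+\lambda w(X)\bigr)=335\,c(X).$$
Each use of Step 3 is followed by Step 2, so there are at most $2n+1$ calls. ∎

## 7. Proof of Theorem 1

When $B$ is large compared with $k$, we branch on the heaviest vertices. When $B$ is small, we search the spanning trees of $R$.

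**Lemma 7.1.** *Let $G$ be reduced with $B>670k$, and list its vertices in order of non-increasing $w$. For every cover $X$ of size at most $k$, there is $i\in\{1,\dots,k\}$ such that $X$ contains at least $i$ of the first $670i$ vertices.*

*Proof.* Let $U$ consist of the first $\min(B,n)$ vertices. By Corollary 5.2, $w(U)\le335\,w(X)$. Each vertex outside $U$ has weight at most $w(U)/B$, so
$$w(X\setminus U)\le 335\,k\,w(X)/B<w(X)/2 .$$
Hence $w(X\cap U)>w(X)/2\ge w(U)/670$.

The restriction of $w$ to $U$ is a nonnegative combination of indicator functions of prefixes of the list. So some prefix $U'$ satisfies $|X\cap U'|>|U'|/670$. Take $i=|X\cap U'|$. ∎

**Lemma 7.2.** *If $G$ is reduced, a cheapest cover of size at most $k$ can be found, if one exists, in time $2^{6B+k}n^{O(1)}$ and polynomial space.*

*Proof.* Let $\beta=\beta(R)\le B$. By Lemma 4.2, it suffices to optimize over the sets $X(T)$.

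Guess the set $\Theta$ of the $\beta$ threads of $R$ from which an optimal $T$ omits an edge. There are at most $2^{3\beta}$ choices. We keep a choice only if every cycle of $R$ contains a thread of $\Theta$. Deleting any one edge $e_\theta$ from each $\theta\in\Theta$ then gives a spanning tree $T$.

Let $A_\theta$ be the intersection of all labels on $\theta$, and let $a(v)$ be the number of $\theta\in\Theta$ with $v\in A_\theta$. Every cycle of $R_v$ contains such a thread, so $a(v)\ge\beta(R_v)$. The forest $T\cap R_v$ is disconnected exactly when more than $\beta(R_v)$ edges of $R_v$ have been deleted. Therefore
$$X(T)=X_0\cup\bigcup_{\theta\in\Theta}\bigl(\ell(e_\theta)\setminus A_\theta\bigr),\qquad X_0=\{v:a(v)>\beta(R_v)\}. \tag{4}$$
The set $X_0$ depends only on $\Theta$.

If $\theta$ has edges $e_1,\dots,e_m$ in order, define
$$\mathrm{Left}(e_i)=\Bigl(\bigcap_{j\le i}\ell(e_j)\Bigr)\setminus A_\theta,\qquad \mathrm{Right}(e_i)=\Bigl(\bigcap_{j\ge i}\ell(e_j)\Bigr)\setminus A_\theta .$$
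Let $\mathrm{In}(e_i)$ be the rest of $\ell(e_i)\setminus A_\theta$.

If $v\in\mathrm{In}(e_i)$, the connected graph $R_v$ misses an edge of $\theta$ on each side of $e_i$. So $v$ occurs in no label on any other thread, and $v\notin X_0$. By (4), $X(T)$ is thus the disjoint union of the sets $\mathrm{In}(e_\theta)$ and the set
$$W=X_0\cup\bigcup_{\theta\in\Theta}\bigl(\mathrm{Left}(e_\theta)\cup\mathrm{Right}(e_\theta)\bigr).$$

On each thread, the Left sets form a chain under inclusion, and so do the Right sets. Hence $W$ is built from $X_0$ by adding one member from each of $2\beta$ known chains, in a fixed order. The result of each addition is determined by the number of new vertices it contributes.

Guess these $2\beta$ numbers and the $\beta$ numbers $|\mathrm{In}(e_\theta)|$. Their sum is at most $k$, so there are at most $\binom{3\beta+k}{k}\le2^{3\beta+k}$ guesses. For each guess, reconstruct $W$. Then, independently for each $\theta\in\Theta$, consider the edges $e$ with $\mathrm{Left}(e)\cup\mathrm{Right}(e)\subseteq W$ and with $|\mathrm{In}(e)|$ as guessed. Choose one for which $\mathrm{In}(e)$ is cheapest. Discard guesses that cannot be realized.

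Each remaining guess gives a cover of size at most $k$, and the correct guess gives an optimal one. ∎

*Proof of Theorem 1.* If $G$ is chordal, return $\emptyset$. If it is not and $k=0$, report failure. Otherwise there are three cases.

* If there is a hole of length at most six, branch on which of its vertices to delete.
* If $G$ is reduced and $B\le670k$, apply Lemma 7.2.
* If $G$ is reduced and $B>670k$, branch over all $i\in\{1,\dots,k\}$ and all $i$-element subsets of the first $670i$ vertices, and delete the chosen subset.

In each branch, decrease $k$ by the number of deleted vertices and recurse, recomputing all structures. Return the cheapest cover found. Lemma 7.1 shows that the branching is exhaustive.

A call has at most $\binom{670i}{i}\le(670e)^i\le2000^i$ branches that delete $i$ vertices. An integer $j$ has at most $2^j$ compositions, so at most $4000^j$ calls occur after exactly $j$ deletions. Each call takes time $2^{O(k)}n^{O(1)}$ apart from recursion. A depth-first traversal uses polynomial space. ∎

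## 8. Proof of Theorem 3

We find a hole that contains only logarithmically many vertices of any minimal cover, although the hole itself may be long.

Let $G$ be reduced, and let $J\subseteq V(G)$ be the union of the branch nodes of $R$. This is a union of at most $2B$ cliques. Theorem 5.1 and Lemma 3.4 give
$$w(J)\le439\,w(X)\quad\text{for every cover }X. \tag{5}$$
Put $\varepsilon=10^{-5}$.

**Lemma 8.1.** *If $H$ is a hole of $G$ and $Y$ is a minimal cover of an induced subgraph of $G$, then $|H\cap Y|\le3|H\cap J|+2$.*

*Proof.* Let the subgraph be $G-W$. The cover $W\cup Y$ of $G$ contains some $X(T)$. By minimality, $Y=X(T)\setminus W$.

Let $P$ be a component of $H-J$. The union of the graphs $R_v$ for $v\in P$ is connected and contains no branch node. So it contains edges from at most one thread, and hence at most one edge outside $T$. All of $P\cap Y$ lies in the label of that edge. A label is a clique, so $|P\cap Y|\le2$. Finally, $H-J$ has at most $\max(1,|H\cap J|)$ components. ∎

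A vertex is *simplicial* if its neighbours form a clique.

**Lemma 8.2.** *Suppose that $G$ is reduced and has no simplicial vertex. Suppose also that some random cover contains each vertex with probability at most $2\varepsilon$. Then $w(Y)\le800B$ for every minimal cover $Y$.*

*Proof.* Call an incidence $(\theta,v)$ *far* if $v$ is the middle vertex of a 35-vertex subpath of the tight path of $\theta$ that avoids $J$. Otherwise call it *near*.

Let $\mu$ be the minimum of $w(X)$ over all covers $X$. A thread $\theta$ has at most $10+34+35|\theta\cap J|$ near incidences. By (5), the total number of near incidences is at most
$$132B+35\,w(J)\le15497\,\mu .$$

We claim that the vertices of any clique account for at most two far incidences. Since tight paths are induced, it suffices to rule out far incidences $(\theta,v)$ and $(\theta',v')$ with $\theta\ne\theta'$ and $v$ touching $v'$. Suppose these exist. Let $Q,Q'$ be their 35-vertex paths, with apex sets $S,S'$. By Lemma 3.5(b), $S\ne S'$.

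The graph $R$ has no leaf. Indeed, if $K$ were a leaf with neighbour $K'$, a vertex of $K\setminus K'$ would lie in only one maximal clique and so be simplicial. Since $Q\cup Q'$ induces a connected graph and avoids $J$, all the graphs $R_u$ with $u\in Q\cup Q'$ are intervals in the interior of one thread of $R$.

Deleting $v$ and its two neighbours from $Q$ leaves two paths of 16 vertices. The intervals of each path lie entirely on one side of $R_v$. They lie on opposite sides, since otherwise the intervals of both neighbours of $v$ would contain the same end of $R_v$. The same holds for $Q'$ and $R_{v'}$, and the intervals $R_v$ and $R_{v'}$ intersect.

By symmetry, assume that the intervals of $Q'$ reach at least as far right as those of $Q$. Then the 16 vertices of $Q$ to the right of $R_v$ all touch $Q'$. By Lemma 3.5(c), some $u\in Q\cup Q'$ lies in $S$ or $S'$. So $G[N(u)]$ contains $L_S$ or $L_{S'}$, and is not chordal. But $G[N(u)]$ is the intersection graph of the subpaths $R_{\{u,z\}}$, $z\in N(u)$, of the path $R_u$. This contradiction proves the claim.

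We may take the random cover $X$ to be minimal. By Corollary 4.3 and the claim, it accounts for at most $2B$ far incidences. Hence
$$\mu\le\mathbb E\,w(X)\le2\varepsilon\cdot15497\,\mu+2B\le\mu/3+2B,$$
so $\mu\le3B$. For every minimal cover $Y$, Theorem 5.1 now gives $w(Y)\le104B+231\mu\le800B$. ∎

**Lemma 8.3.** *Every reduced graph $G$ has a hole with $O(\log(\tau(G)+1))$ vertices in $J$.*

*Proof.* Write $\tau=\tau(G)$. Throughout this proof, $J$ is the set defined for $G$. Call an induced subgraph *good* if it has a random cover that is contained in $J$ and contains each vertex with probability at most $\varepsilon$.

The graph $G$ is not good. Otherwise (5) would give
$$0<\mathbb E\,w(X)\le\varepsilon\,w(J)\le439\,\varepsilon\,\mathbb E\,w(X),$$
which is impossible.

Let $F$ be a minimal induced subgraph that is not good. Chordal graphs are good, and simplicial vertices lie in no hole. So $F$ is reduced and has no simplicial vertex. Let $w',B',b'_S,\Gamma'_S$ be the objects of Section 3 for $F$, and put $J_F=J\cap V(F)$.

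If $|J_F|<1/\varepsilon$, any hole of $F$ will do. Otherwise, choose $v\in J_F$ uniformly at random and add it to a random cover witnessing that $F-v$ is good. This gives a random cover of $F$ inside $J_F$ that contains each vertex with probability at most $2\varepsilon$. By Lemma 8.2, every minimal cover $Y$ of $F$ has $w'(Y)\le800B'$.

We next show that
$$\varepsilon\,w'(J_F)<800B'. \tag{6}$$
Since $F$ is not good, the minimax theorem gives costs $c\ge0$ on $J_F$ such that $c(X)>\varepsilon c(J_F)$ for every cover $X\subseteq J_F$ of $F$.

Suppose (6) fails. Let $\lambda\ge0$ be the largest number such that $c'=c-\lambda w'\ge0$ on $J_F$, and choose $v\in J_F$ with $c'(v)=0$. Since $F-v$ is good, it has a cover $X\subseteq J_F$ with $c'(X)\le\varepsilon c'(J_F)$. Let $Y\subseteq X+v$ be a minimal cover of $F$. Then
$$c(Y)=c'(Y)+\lambda w'(Y)\le\varepsilon c'(J_F)+\lambda\varepsilon w'(J_F)=\varepsilon c(J_F).$$
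This contradiction proves (6).

Put $C_0=800/\varepsilon$. By (6), there is a clique $S$ with $b=b'_S>0$ such that
$$\sum_{\theta\text{ a thread of }\Gamma'_S}|\theta\cap J|<C_0\,b .$$
Form a multigraph $M$ on the branch vertices of $\Gamma'_S$, with one edge for each thread that has at most $2C_0$ vertices in $J$. Fewer than $b/2$ threads are omitted, so $\beta(M)>b/2\ge|E(M)|/6$.

Let $M'$ be a minimal subgraph of $M$ with $\beta(M')>|E(M')|/6$. By minimality, $M'$ has minimum degree at least two, and each of its threads has at most five edges. Replace each thread of $M'$ by a single edge.

If this creates a loop or parallel edges, then $M$ has a cycle with at most ten edges. Otherwise we obtain a simple graph $M''$ of minimum degree at least three that is a minor of $\Gamma'_S$. By Lemma 3.4, the graph $\Gamma'_S$ becomes a forest after deleting at most $\tau$ vertices. The same then holds for each of its minors, so each simple minor has minimum degree at most $\tau+1$. By the theorem of Diestel and Rempel quoted in Section 2, $M''$ has girth at most $6\log(\tau+1)+3$.

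In both cases, $\Gamma'_S$ has a cycle $C$ with $O(\log(\tau+1))$ vertices in $J$. By Lemma 3.3(a), $C$ is not a sum of triangles of $F[V(C)]$. So $F[V(C)]$ contains a hole. ∎

**Proposition 8.4.** *There is an absolute constant $C_1$ with the following property. In every non-chordal graph $G$, one can find in polynomial time a hole $H$ such that*
$$|H\cap Y|\le C_1\log(\tau(G)+1)$$
*for every minimal cover $Y$ of every induced subgraph of $G$.*

*Proof.* Take a hole of length at most six if there is one. Otherwise take a hole minimizing $|H\cap J|$, and apply Lemmas 8.1 and 8.3.

To find such a hole, try every induced path $avb$. Find an $a$–$b$ path in $G-(N[v]\setminus\{a,b\})$ with the fewest vertices in $J$, shortcut it to an induced path, and add $v$. ∎

*Proof of Theorem 3.* Let $G_1=G$ and $\tau=\tau(G)$. While $G_i$ is not chordal, take the hole $H_i$ given by Proposition 8.4 and put $G_{i+1}=G_i-V(H_i)$. This produces disjoint holes $H_1,\dots,H_m$. If $m\ge k$, we are done.

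Otherwise put $X_{m+1}=\emptyset$. For $i=m,\dots,1$, the set $V(H_i)$ is a cover of $G_i-X_{i+1}$. Choose a minimal cover $Y_i\subseteq V(H_i)$ of that graph, and put $X_i=X_{i+1}\cup Y_i$. Then $X_1$ is a cover of $G$, and
$$\tau\le|X_1|\le C_1k\log(\tau+1).$$
This implies $\log(\tau+1)=O(\log k)$, and so $|X_1|=O(k\log k)$.

For the integrality gap, run the procedure of Section 6 with $w$ equal to the indicator function of the hole given by Proposition 8.4. The multipliers $\lambda_H$ satisfy $\sum_{H\ni v}\lambda_H\le c(v)$ for every vertex $v$. By weak duality, $\sum_H\lambda_H$ is at most the optimum of the linear program.

Every vertex of the output $Y$ has had its cost reduced to zero. Moreover, the restriction of $Y$ to each graph in the recursion is a minimal cover of that graph. Therefore
$$c(Y)=\sum_H\lambda_H|H\cap Y|\le C_1\log(\tau+1)\sum_H\lambda_H .\qquad∎$$
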